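\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{algorithm}{Algorithm}
\newtheorem*{openprob}{Open Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sl}{\mathbb S}
\newcommand{\Cy}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\din}{\partial^{\mathrm{in}}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\bydef}{\coloneqq}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wid}{wd}

\begin{document}
\title{Preparing quantum Gibbs states in ordered phases}
\author{Claude}
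\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a polynomial-time quantum algorithm that prepares the
low-temperature Gibbs states of weak quantum perturbations of classical
spin systems on $\Z^d$, $d\ge2$. It applies to every stable phase of a
translation-invariant system satisfying the Peierls condition, including
at points of phase coexistence. The perturbation need not be commuting,
stoquastic or symmetric, and its allowed strength does not depend on the
temperature. The main step is an operator form of the Peierls argument,
which shows that the thermofield double of a stable phase is the unique
gapped ground state of a small quasi-local perturbation of a
non-interacting Hamiltonian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantum computer can prepare the Gibbs state of a local Hamiltonian in
polynomial time at high temperature~\cite{GMC,RFA}, in one
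dimension~\cite{BB,Kim}, and for weakly interacting
fermions~\cite{SMBB,TZ}. None of these regimes contains a phase
transition. Below a transition the standard tool, a dissipative Gibbs
sampler~\cite{CKG}, can mix very slowly~\cite{GKZ,Slow}.

The best understood ordered phases arise by adding a weak quantum
perturbation to a classical system with finitely many ground states.
Their equilibrium properties have been known for thirty years from
quantum Pirogov--Sinai theory~\cite{BKU,DFF}. Whether their Gibbs states
can be prepared efficiently has, to our knowledge, remained open. We
show that they can. Here is a special case.

\begin{theorem}\label{thmIsing}
For $d\ge2$ there are $\beta^\star,\lambda^\star>0$ with the following
property. Let
\[
H=-\sum_{\langle x,y\rangle}\sigma^z_x\sigma^z_y+\sum_xV_x,
\]
where the $V_x$ are the translates of any Hermitian operator of norm at
most $\lambda^\star$ on a cube of $3^d$ qubits, and fix
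$\beta\ge\beta^\star$. For at least one of the boundary conditions $\pm$,
and for both if $V_x$ commutes with the global spin flip, the Gibbs
state of $H$ on a box of $n$ sites can be prepared to trace distance
$\eps$ in time polynomial in $n$ and $1/\eps$.
\end{theorem}

We in fact prepare a purification. For an operator $O$ write
$\ket O\bydef\sum_{\sigma,\sigma'}\bra\sigma O\ket{\sigma'}\,\ket{\sigma,\sigma'}$.
The \emph{thermofield double} of $H$ is the unit vector proportional to
$\ket{e^{-\beta H/2}}$. Discarding its second register leaves the Gibbs
state $e^{-\beta H}/\Tr e^{-\beta H}$.

\subsection{Quantum perturbations of classical systems}

Each site of $\Z^d$ carries a qudit with basis $[r]=\{1,\dots,r\}$. For
$A\subset\Z^d$ let $B_k(A)$ be the set of sites within $\ell^\infty$
distance $k$ of $A$, and put $B(x)=B_1(\{x\})$. We consider Hamiltonians
$\sum_x(\Phi_x+V_x)$ in which $\Phi_x$ and $V_x$ are the translates of two
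Hermitian operators on $B(0)$, with efficiently computable entries. We
write $\lambda=\|V_x\|$. The classical part satisfies the Peierls
condition in the following form.

\begin{assumption}\label{asPeierls}
The operator $\Phi_x$ is diagonal. There are a non-empty set
$\Xi\subseteq[r]$ of \emph{ground states} and a number $J$ such that
$\Phi_x(\sigma)=0$ if $\sigma$ is constant on $B(x)$ with value in $\Xi$,
and $1\le\Phi_x(\sigma)\le J$ otherwise.
\end{assumption}

Interactions of larger range, and periodic ground states, are brought to
this form by grouping sites into blocks. Small classical fields that
split the ground states are counted as part of $V$.

For a finite set $U\subset\Z^d$ let $U^\circ=\{x:B(x)\subseteq U\}$. The
Hamiltonian with boundary condition $g\in\Xi$ acts on the qudits of
$U^\circ$ and is
\[
H^g_U\bydef\sum_{x\in U}\Phi_x+\sum_{x:\,B(x)\subseteq U^\circ}V_x ,
\]
where all spins outside $U^\circ$ are set to $g$. We call $U$ a
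\emph{region} if $\Z^d\setminus U$ is connected under $\ell^\infty$
adjacency.

At low temperature each ground state has a metastable free energy, and
those for which it is minimal are called \emph{stable}. We give the
definition in Section~\ref{secStable}. At least one ground state is
stable. All are stable if the permutations of $[r]$ that preserve $\Phi$
and $V$ act transitively on $\Xi$. Distinct stable ground states give
distinct phases (Remark~\ref{remOrder}).

\begin{theorem}\label{thmMain}
For $d\ge2$ and $r\ge2$ there are $\beta^\star=\beta^\star(d,r)$ and
$\lambda^\star=\lambda^\star(d,r)>0$ with the following property. Suppose
that Assumption~\ref{asPeierls} holds, $\lambda\le\lambda^\star$,
$\beta\ge\beta^\star$, and $g$ is stable. There is a quantum algorithm
that, given a region $U$ with $n$ sites and $0<\eps<1/2$, prepares the
thermofield double of $H_U^g$, and hence its Gibbs state, to trace
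distance $\eps$. It runs in time $(n/\eps)^{C\beta}$, where $C=C(d,r,J)$.
\end{theorem}

The other ground states may be stable or not. The running time is
polynomial at every fixed temperature, but its exponent grows with
$\beta$; see Section~\ref{secConclude}.

\begin{example}
For the Ising and Potts ferromagnets let $\Phi_x$ count the disagreeing
nearest-neighbour pairs in $B(x)$. Every such pair lies in
$2\cdot3^{d-1}$ of these cubes, so $\sum_x\Phi_x$ is the usual
Hamiltonian up to scaling and a shift. Thus Theorem~\ref{thmIsing}
follows from Theorem~\ref{thmMain}.
\end{example}

The algorithm rests on a structural result. Place two qudits at each
site of $U$, with those outside $U^\circ$ in the state $\ket g$. For each
qudit $c$ let $q_c=1-\ket g\bra g_c$, and put $N=\sum_cq_c$.

\begin{theorem}\label{thmParent}
Under the hypotheses of Theorem~\ref{thmMain} there are operators
$F_c=1+\sum_{k\ge1}F_c^{(k)}$, where $F_c^{(k)}$ acts within distance $k$
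of $c$ and has norm at most $e^{-2k}$, such that
\[
K\bydef\sum_cF_c^\dagger q_cF_c
\]
annihilates the thermofield double of $H^g_U$. For every $s\in[0,1]$ the
Hamiltonian $(1-s)N+sK$ has a unique ground state and spectral gap at
least $1/2$.
\end{theorem}

\subsubsection{Related results}

The closest earlier work is that of Helmuth and Mann~\cite{HM}. For
systems of this kind in which all ground states are stable, they give a
classical approximation scheme for the partition function. They combine
the contour representation of~\cite{BKU} with the method of Helmuth,
Perkins and Regts~\cite{HPR}. That method also samples from classical
models, but quantum contour weights are not probabilities, and the
algorithm of~\cite{HM} does not produce a state.

Brand\~ao and Kastoryano~\cite{BK} and Chen and Rouz\'e~\cite{CR} prepare
Gibbs states by patching together regions of polylogarithmic size, which
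takes quasi-polynomial time in general. They assume decay of
correlations for the Hamiltonian restricted to any subregion, and this
fails in an ordered ferromagnet. Rouz\'e and Stilck Fran\c ca~\cite{RF}
prove rapid mixing under quantum versions of the Dobrushin--Shlosman
uniqueness conditions. Yin and Khemani~\cite{YK}, strengthening work of
Ma, Khemani and Sang~\cite{MKS}, connect the thermofield doubles of
\emph{commuting} Hamiltonians by quasi-local evolutions along paths with
strong decay of correlations. For stoquastic models, state preparation
can be reduced to computing classical marginals; see~\cite{Vuong} for the
transverse-field Ising model, and~\cite{TFIM} for Gibbs samplers on that
model. Adiabatic preparation of a purified Gibbs state through a gapped
parent Hamiltonian was used at high temperature by Ge, Moln\'ar and
Cirac~\cite{GMC}; see also~\cite{CKG,RFA}.

\subsection{Overview of the algorithm}

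\subsubsection{The obstacle}
The vector $\ket{e^{-\beta H/2}}$ is a superposition of collections of
droplets in a background of $g$. If the vector attached to a droplet had
norm exponentially small in its volume, we could write the state as the
exponential of a small creation operator, in the manner of Kirkwood and
Thomas~\cite{KT}. But a droplet is penalized only on its surface. Its
interior is in another phase, with its own fluctuations, and so its norm
can be exponentially \emph{large} in its volume.

\subsubsection{An operator Peierls argument}
In Pirogov--Sinai theory the weight of a droplet is divided by the
partition function of the phase $g$ in the same volume. We replace this
quotient by the rank-one operator that sends the vector of the phase $g$
to the vector of the droplet. For stable $g$ its norm is exponentially
small in the surface. The operator can be applied only after the volume
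has been disentangled from its surroundings by freezing a collar around
it. Freezing one cell is in turn achieved by subtracting the droplets
that cover it. This recursion converges, because the size of a collar is
a surface and not a volume. Its solution gives the operators $F_c$.

\subsubsection{Implementation}
As in~\cite{HPR}, only droplets of surface $O(\log(n/\eps))$ matter, and
they can be listed. Such a droplet may contain
$\log^{d/(d-1)}(n/\eps)$ qudits, too many for brute force, and its
interior may be in an unstable phase. We implement its operator in time
exponential in the surface by a method that makes no use of the phase of
the interior. Adiabatic evolution from $N$ to $K$ completes the
algorithm.

\subsection{Organization and conventions}
Section~\ref{secPolymer} constructs parent Hamiltonians for polymer
models with vector weights. Section~\ref{secContour} writes the
thermofield double in this form, and Section~\ref{secPeierls} verifies the
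hypothesis on the weights. Section~\ref{secAlg} contains the algorithm,
and Section~\ref{secConclude} lists open problems.

The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the
operator norm of a linear map. Implied constants depend only on $d$, $r$
and $J$ unless we say otherwise.

\section{Polymer states}\label{secPolymer}

\subsection{Polymers}

Fix an integer $M\ge2$. We use two space-time lattices, the \emph{slab}
$\Sl=\Z^d\times\{1,\dots,M\}$ and the \emph{cylinder}
$\Cy=\Z^d\times(\Z/2M\Z)$. Their elements are \emph{cells}. Distinct
cells are adjacent if they differ by at most one in every coordinate.
Put $\Delta=3^{d+1}$, and let $\pi$ be the projection to $\Z^d$.

For a finite set $D$ of cells, $\partial D$ is the set of cells outside
$D$ with a neighbour in $D$, and $\din D$ is the set of cells in $D$ with
a neighbour outside. Their sizes are within a factor $\Delta$ of each
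other. Put $D^+=D\cup\partial D$ and $D^\circ=D\setminus\din D$, so that
$\partial(D^\circ)\subseteq\din D$.

A finite set is \emph{full} if its complement is connected. A
\emph{polymer} is a non-empty connected full set $X$, and its
\emph{surface} is $\ell(X)=|\partial X|$. Its \emph{width} $\wid(X)$ is the
number of values taken on $X$ by the first coordinate. Two polymers
$X,X'$ are \emph{distant} if $X^+\cap X'=\emptyset$.

\begin{lemma}\label{lemGeom}
Let $X$ be a polymer in $\Sl$ or $\Cy$, and let $c$ be a cell.
\begin{enumerate}[(a)]
\item The sets $\partial X$ and $\din X$ are connected.
\item The set $\pi(X^+)$ has diameter less than $\ell(X)$.
\item For some $c_0=c_0(d)$, at most $e^{c_0k}$ polymers of surface $k$
  contain $c$. They can be listed in time $e^{O(k)}M^{O(1)}$.
\item $\wid(X)\le\ell(X)$, \ $|X|\le\wid(X)\ell(X)$, and
  $|\pi(X)|^{1-1/d}\le\ell(X)$.
\end{enumerate}
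\end{lemma}

\begin{proof}
For (a) we use Tim\'ar's argument~\cite{Timar}. On the edges between $X$
and $X^c$, take the equivalence relation generated by lying in a common
triangle. It suffices to show that there is one class. Every triangle
contains zero or two edges of a given class. Every cycle is a sum
modulo two of triangles and, in $\Cy$, of a time circle far from $X$. So
every cycle contains an even number of edges of the class. If there were
two classes, we could join an edge of each by a path in $X$ and a path
in $X^c$, and this cycle would contain exactly one.

The extreme values of a spatial coordinate on $X^+$ are attained on
$\partial X$, so (b) follows from (a). If $c\in X$ and $\ell(X)=k$, then
$\partial X$ is a connected set of size $k$ containing one of
$c+e_1,\dots,c+ke_1$, and $X$ is the component of $c$ in its complement.
There are at most $(e\Delta)^k$ connected sets of size $k$ through a given
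cell, and they can be listed in time $e^{O(k)}$. This gives (c).

Every line in a spatial coordinate direction that meets $X$ also meets
$\partial X$. Lines in directions $e_2$ and $e_1$ give the first two
bounds in (d). For the same reason each coordinate projection of
$\pi(X)$ to $\Z^{d-1}$ has at most $\ell(X)$ points, and the last bound is
the Loomis--Whitney inequality.
\end{proof}

We will need the stability of the gap of a non-interacting Hamiltonian.
The following is the case of \cite[Theorem~1]{BHM} in which the
unperturbed ground state is a product. That theorem is stated on a
torus; one embeds $U$ in a large torus by adding unperturbed qudits.

\begin{theorem}[Bravyi, Hastings and Michalakis~\cite{BHM}]\label{thmBHM}
There is $J_0=J_0(d,r)>0$ with the following property. Let
$U\subset\Z^d$ be finite, and let $N$ be as in the introduction. For
$x\in U$ and $m\ge1$ let $Y_{x,m}$ be a Hermitian operator acting within
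distance $m$ of $x$, with $\|Y_{x,m}\|\le J_0e^{-2m}$. Then
$N+\sum_{x,m}Y_{x,m}$ has a unique ground state and gap at least $1/2$.
\end{theorem}

For the rest of the paper fix $\kappa=\kappa(d,r)\ge4$ so large that
\begin{equation}\label{eqKappa}
\sum_{k\ge1}k2^ke^{(c_0-\kappa/2)k}\le\frac12,\qquad
\delta\bydef\sum_{k\ge1}e^{(c_0+2-\kappa)k}\le\Delta^{-2},
\end{equation}
and $2(m+1)e^{-\kappa m/2}\le J_0e^{-2m}$ for all $m\ge1$.

\subsection{Vector weights}

In the rest of this section we work in $\Sl$. Each cell at time $1$ or
time $M$ carries a qudit, and the other cells carry the space $\C$. Let
$\cH_D$ be the tensor product over the cells of $D$. We regard a vector
in $\cH_D$ as a vector on any larger set by putting the remaining qudits
in the state $\ket g$. Operators are extended by the identity.

Suppose each polymer $X$ has a \emph{weight} $\phi(X)\in\cH_X$. The
\emph{polymer state} of a finite set $D$ is
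\begin{equation}\label{eqPsi}
\Psi(D)\bydef\sum_{\{X_1,\dots,X_k\}}\phi(X_1)\otimes\dots\otimes\phi(X_k),
\end{equation}
where the sum is over all sets, including the empty one, of pairwise
distant polymers contained in $D$. We do not assume that the weights are
small.

\begin{assumption}\label{asWeights}
For every polymer $X$ we have $\Psi(X)\ne0$ and
$\|\phi(X)\|\le e^{-\kappa\ell(X)}\|\Psi(X)\|$.
\end{assumption}

Under this assumption the operator
\[
A_X\bydef\frac{\ket{\phi(X)}\bra{\Psi(X)}}{\|\Psi(X)\|^2}
\]
on $\cH_X$ has norm at most $e^{-\kappa\ell(X)}$. If $X\subseteq D$, then a
polymer in $D\setminus\partial X$ lies in $X$ or outside $X^+$. Hence
$\Psi(D\setminus\partial X)=\Psi(X)\otimes\Psi(D\setminus X^+)$. Separating
the terms of~\eqref{eqPsi} in which some polymer contains the cell $c$, we
obtain
\begin{equation}\label{eqKS}
\Psi(D\setminus\{c\})=\Psi(D)-\sum_{X:\,c\in X\subseteq D}A_X\Psi(D\setminus\partial X).
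\end{equation}
This is a vector form of the Kirkwood--Salsburg equation for
polymers~\cite{GK}.

\subsection{Freezing a cell}

We now solve~\eqref{eqKS} by operators. Define formal series $F_{D,c}$ in
the non-commuting symbols $A_X$ by
\begin{equation}\label{eqF}
F_{D,c}=1-\sum_{X:\,c\in X\subseteq D}A_XF_{D,\partial X},
\qquad
F_{D,S}=F_{D_{k-1},c_k}\cdots F_{D_1,c_2}F_{D_0,c_1}.
\end{equation}
Here $c_1,\dots,c_k$ are the cells of $S$ in lexicographic order and
$D_j=D\setminus\{c_1,\dots,c_j\}$. Give $A_X$ degree $\ell(X)\ge1$. Then
\eqref{eqF} determines the terms of each degree from those of lower
degree. Each term is a word in the $A_X$ with a sign, and we do not
combine equal words. Let $F^{(k)}_{D,c}$ be the sum of the terms of
degree $k$.

\begin{lemma}\label{lemFreeze}
Suppose Assumption~\ref{asWeights} holds.
\begin{enumerate}[(a)]
\item The series $F_{D,c}$ has at most $2e^{\kappa b/2}$ terms of degree at
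  most $b$. They can be listed in time $e^{O(b)}(M+|D|)^{O(1)}$.
\item For $k\ge1$ the operator $F_{D,c}^{(k)}$ acts within spatial
  distance $k$ of $c$ and has norm at most $e^{-\kappa k/2}$. The series
  converges absolutely, and $\|F_{D,c}\|\le2$.
\item $F_{D,c}\Psi(D)=\Psi(D\setminus\{c\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give a term of degree $k$ the mass $e^{-\kappa k/2}$. We show by induction
on $b$ that the terms of degree at most $b$ in any $F_{D,c}$ have total
mass at most $2$. Indeed, by \eqref{eqF}, Lemma~\ref{lemGeom}(c) and
\eqref{eqKappa}, those of positive degree have mass at most
\[
\sum_{X\ni c}e^{-\kappa\ell(X)/2}2^{\ell(X)}\le\tfrac12 .
\]
This gives the count in (a). The terms can be listed by a depth-first
expansion of~\eqref{eqF}. The search has no dead ends, since a partial
term is completed by choosing $1$ in every remaining factor.

A word of degree $k$ has norm at most $e^{-\kappa k}$, which gives the
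norm bounds in (b). The claim about supports follows from
Lemma~\ref{lemGeom}(b) by induction on $k$.

For (c), fix a finite set $D_*$, and let $\mu$ be the maximum of
$\|F_{D,c}\Psi(D)-\Psi(D\setminus\{c\})\|$ over $D\subseteq D_*$ and all $c$.
It is finite, as the difference vanishes for $c\notin D$. Telescoping the
product in~\eqref{eqF} gives
\[
\|F_{D,S}\Psi(D)-\Psi(D\setminus S)\|\le|S|\,2^{|S|}\mu .
\]
Now apply \eqref{eqF} to $\Psi(D)$ and subtract~\eqref{eqKS}. This gives
\[
\mu\le\mu\sum_{k\ge1}e^{c_0k}e^{-\kappa k}k2^k\le\mu/2,
\]
so $\mu=0$.
\end{proof}

\subsection{The parent Hamiltonian}

\begin{theorem}\label{thmAbstract}
Suppose Assumption~\ref{asWeights} holds. Let $U\subset\Z^d$ be finite,
and put $D=U\times\{1,\dots,M\}$ and $K=\sum_cF_{D,c}^\dagger q_cF_{D,c}$,
where the sum is over the cells of $D$ that carry a qudit. Then
$K\Psi(D)=0$. For every $s\in[0,1]$ the Hamiltonian $(1-s)N+sK$ has a
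unique ground state and gap at least $1/2$.
\end{theorem}

\begin{proof}
In $\Psi(D\setminus\{c\})$ the qudit $c$ is in the state $\ket g$. So
$q_cF_{D,c}\Psi(D)=0$ by Lemma~\ref{lemFreeze}(c). Next write
$K=N+\sum_{x\in U}\sum_{m\ge1}Y_{x,m}$, where
\[
Y_{x,m}=\sum_{c\in\{(x,1),(x,M)\}}\ \sum_{k=0}^m
\bigl(F_{D,c}^{(k)}\bigr)^\dagger q_cF_{D,c}^{(m-k)}.
\]
This operator is Hermitian and acts within distance $m$ of $x$. Its norm
is at most $2(m+1)e^{-\kappa m/2}\le J_0e^{-2m}$. Apply
Theorem~\ref{thmBHM} to the operators $sY_{x,m}$.
\end{proof}

\begin{remark}
The Hamiltonian $K$ creates and removes whole droplets. In this respect
it resembles the birth-and-death dynamics of classical contours
in~\cite{FFG} more than a local Gibbs sampler.
\end{remark}

\section{The contour representation}\label{secContour}

We use the space-time expansion of~\cite{BKU}, in the
inclusion--exclusion form of~\cite{HM}. Define $\eta=\eta(d,r)$ by
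\begin{equation}\label{eqEta}
e\Delta\cdot2r^{2\cdot3^d}\cdot e^{1+2\Delta}\,\eta=\tfrac12e^{-2\kappa\Delta},
\end{equation}
and set
\[
\tau_0=\log(1/\eta),\qquad\beta^\star=4\tau_0,\qquad
\lambda^\star=\frac{\log(1+\eta^{5^d})}{2\tau_0}.
\]
For $\beta\ge\beta^\star$ let $M=\lfloor\beta/(2\tau_0)\rfloor\ge2$ and
$\tau=\beta/(2M)$. Then $\tau_0\le\tau\le2\tau_0$. If
$\lambda\le\lambda^\star$, it follows that
\begin{equation}\label{eqSmall}
e^{-\tau}\le\eta,\qquad e^{\tau\lambda}-1\le\eta^{5^d}.
\end{equation}

\subsection{Configurations}

For finite $A\subset\Z^d$ define the Hermitian operator
\[
T_A\bydef\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}
\exp\Bigl[-\tau\Bigl(\sum_{x\in\Z^d}\Phi_x+\sum_{x\in A'}V_x\Bigr)\Bigr].
\]
It acts on spin assignments that equal a ground state outside a finite
set, and it changes only spins in $B_1(A)$. The terms $\Phi_x$ with
$x\notin B_2(A)$ commute with all the others, so
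\begin{equation}\label{eqTA}
T_A=T'_A\prod_{x\notin B_2(A)}e^{-\tau\Phi_x},
\end{equation}
where $T'_A$ is defined like $T_A$ but using only the $\Phi_x$ with
$x\in B_2(A)$. In the Dyson series for $T'_A$, the terms that survive are
those that use every $V_x$ with $x\in A$. Since $\Phi_x\ge0$, this gives
$\|T'_A\|\le(e^{\tau\lambda}-1)^{|A|}$.

A \emph{configuration} $\omega$ on $\Sl$ consists of spin assignments
$\sigma_0,\dots,\sigma_M\in[r]^{\Z^d}$ and finite sets of \emph{marks}
$A_1,\dots,A_M\subset\Z^d$. We require that all $\sigma_t$ equal one ground
state outside a finite set, and that $\sigma_t=\sigma_{t-1}$ outside
$B_1(A_t)$. Configurations on $\Cy$ are defined in the same way, with
$t\in\Z/2M\Z$. The weight of a configuration is
\[
w(\omega)\bydef\prod_t\bra{\sigma_{t-1}}T_{A_t}\ket{\sigma_t}.
\]

The spins \emph{attached} to the cell $(x,t)$ are $\sigma_{t-1}(y)$ and
$\sigma_t(y)$ for $y\in B(x)$. For $h\in\Xi$, the cell is \emph{$h$-good} if
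$x\notin B_2(A_t)$ and all its attached spins equal $h$. We call $h$ its
\emph{label}. A cell that is not $h$-good for any $h$ is \emph{bad}.

\begin{lemma}\label{lemLocal}
The following hold on both $\Sl$ and $\Cy$.
\begin{enumerate}[(a)]
\item Adjacent good cells have the same label.
\item At most $(2r^{2\cdot3^d})^{|\gamma|}$ configurations have a given
  non-empty set $\gamma$ of bad cells. Each satisfies
  $|w(\omega)|\le\eta^{|\gamma|}$.
\item Let $D$ be finite. The configurations $\omega$ in which all of
  $\partial D$ is $h$-good correspond bijectively to the pairs
  $(\omega^{\rm in},\omega^{\rm out})$ such that all of $D^c$ is $h$-good in
  $\omega^{\rm in}$ and all of $D^+$ is $h$-good in $\omega^{\rm out}$. We
  have $w(\omega)=w(\omega^{\rm in})w(\omega^{\rm out})$. A cell of $D$ has the
  same status and attached spins in $\omega$ as in $\omega^{\rm in}$, and a
  cell of $D^c$ has the same as in $\omega^{\rm out}$.
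\end{enumerate}
\end{lemma}

\begin{proof}
Adjacent cells share an attached spin, which proves (a). It also shows
that the spins attached to $\gamma$ determine the label on every component
of $\gamma^c$. All marks lie in $\gamma$, and the count in (b) follows. A bad
cell $(x,t)$ either has $\Phi_x(\sigma_t)\ge1$ and $x\notin B_2(A_t)$, or is
one of at most $5^d|A_t|$ cells with $x\in B_2(A_t)$. So the bound on the
weight follows from \eqref{eqSmall} and \eqref{eqTA}.

For (c), call a spin \emph{inner} if it is attached only to cells of
$D$. The cells to which a spin is attached form a connected set. So a
spin that is attached to $D$ and is not inner is attached to
$\partial D$, and equals $h$. Similarly, for $x\in A_t$ the set
$B_2(\{x\})\times\{t\}$ is connected and bad, so it lies in $D$ or outside
$D^+$. Call the mark $x$ inner in the first case. Let $\omega^{\rm in}$ keep
the inner spins and marks, and let $\omega^{\rm out}$ keep the others. In
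each, set the remaining spins to $h$. This is a bijection with the
stated effect on cells.

Let $A'$ and $A''$ be the inner and the other marks at time $t$. Then
$B_2(A')\cap B_2(A'')=\emptyset$. Hence the terms defining $T'_{A'}$ commute
with those defining $T'_{A''}$, and $T'_{A_t}=T'_{A'}T'_{A''}$. Neither
factor changes a spin on which the other depends, so the matrix element
factorizes. The factor for $A'$ involves only spins attached to $D$, and
that for $A''$ only spins attached to $D^c$. Each remaining factor
in~\eqref{eqTA} belongs to a single cell, and equals $1$ if that cell is
good. Therefore the weight factorizes.
\end{proof}

\subsection{The thermofield double as a polymer state}

On $\Sl$ we store $\sigma_0(x)$ in the qudit of the cell $(x,1)$, and
$\sigma_M(x)$ in that of $(x,M)$. For $g\in\Xi$ and a finite set $D$ put
\[
\Omega^g(D)\bydef\sum_{\omega:\ D^c\text{ is $g$-good}}w(\omega)\ket{\sigma_0,\sigma_M}\in\cH_D .
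\]
Let $D_t=\{x:(x,t)\in D\}$. The condition on $\omega$ says that
$B_2(A_t)\subseteq D_t$ and that $\sigma_{t-1}=\sigma_t=g$ outside
$(D_t)^\circ$, for every $t$. Summing over the marks therefore gives
\begin{equation}\label{eqProduct}
\Omega^g(D)=\ket{P_1e^{-\tau H^g_{D_1}}\cdots P_Me^{-\tau H^g_{D_M}}},
\end{equation}
where $P_t$ projects the qudits outside $(D_t)^\circ$ onto $\ket g$. In
particular,
\begin{equation}\label{eqTFD}
\Omega^g(U\times\{1,\dots,M\})=\ket{e^{-\beta H_U^g/2}} .
\end{equation}

For a polymer $X$, let $\phi^g(X)$ be the part of the sum $\Omega^g(X)$ in
which no cell of $\din X$ is $g$-good. By inclusion--exclusion,
\begin{equation}\label{eqPhi}
\phi^g(X)=\sum_{S\subseteq\din X}(-1)^{|S|}\Omega^g(X\setminus S).
\end{equation}
Let $\Psi^g(D)$ be the polymer state~\eqref{eqPsi} with these weights.

On $\Cy$ we make the same definitions without the vector
$\ket{\sigma_0,\sigma_M}$. The results are numbers. We write
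$\varphi^g(Y)$ for the weight of a polymer $Y\subset\Cy$, and $Z^g(D)$ for
the sum~\eqref{eqPsi}.

\begin{lemma}\label{lemRep}
If $D\subset\Sl$ is full, then $\Omega^g(D)=\Psi^g(D)$. If $D\subset\Cy$ is
full, then $\Omega^g(D)=Z^g(D)$.
\end{lemma}

\begin{proof}
For a configuration in the sum $\Omega^g(D)$, let $O$ be the component of
the $g$-good cells that contains $D^c$. The components of $O^c$ are
pairwise distant polymers in $D$.

Conversely, let $X_1,\dots,X_k$ be pairwise distant polymers in $D$. The
complement of their union is connected, because a path can be rerouted
around each $X_i$ through $\partial X_i$, by Lemma~\ref{lemGeom}(a). So
$O^c=\bigcup_iX_i$ if and only if every cell outside the union is
$g$-good and no cell of any $\din X_i$ is. By Lemma~\ref{lemLocal}(c), the
sum over these configurations is the product of the weights of the
$X_i$.
\end{proof}

\section{The Peierls estimate}\label{secPeierls}

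In this section we verify Assumption~\ref{asWeights} for stable $g$.
Squared norms on $\Sl$ are partition functions on $\Cy$, so the
assumption reduces to a scalar estimate. The proof of that estimate is
Zahradn\'ik's~\cite{Z}, in the form for complex weights
of~\cite{BI,BKU}. We include it because our polymers differ from the
usual contours. Until Section~\ref{secDouble} we work in $\Cy$.

\subsection{The cluster expansion}

Call two polymers $Y,Y'$ \emph{compatible} if they are distant, or
$Y'\subseteq Y^\circ$, or $Y\subseteq(Y')^\circ$. For a translation-invariant
function $\zeta$ on polymers, let $Z_\zeta(D)$ be the sum of
$\prod_i\zeta(Y_i)$ over all sets of pairwise compatible polymers in $D$.
Grouping by the maximal polymers gives
\begin{equation}\label{eqNested}
Z_\zeta(D)=\sum_{\substack{\{Y_i\}\text{ in }D\\\text{pairwise distant}}}
\ \prod_i\zeta(Y_i)Z_\zeta(Y_i^\circ).
\end{equation}
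Put $\delta_\zeta=\sum_{Y\ni0}|\zeta(Y)|e^{\ell(Y)}$.

\begin{lemma}\label{lemCluster}
Suppose $|\zeta(Y)|\le e^{-\kappa\ell(Y)}$ for all $Y$. Then there is a
number $f_\zeta$ with $|f_\zeta|\le\delta_\zeta\le\delta$ such that, for every
finite $D$, we have $Z_\zeta(D)\ne0$ and
\[
\bigl|\log|Z_\zeta(D)|-f_\zeta|D|\bigr|\le\delta|\partial D| .
\]
If $\zeta'$ is obtained by setting $\zeta$ to zero on a
translation-invariant family of polymers, then
$\log|Z_{\zeta'}(D)|\le\log|Z_\zeta(D)|+\delta_{\zeta-\zeta'}|D|$.
\end{lemma}

\begin{proof}
We first check that $Y$ and $Y'$ are compatible when $\partial Y$ and
$\partial Y'$ are at distance more than one. In that case the connected
set $\partial Y'$ lies in $Y^\circ$ or outside $Y^+$. If it lies in
$Y^\circ$, then the infinite connected set $Y^c$ avoids $\partial Y'$ and
hence $Y'$. So $(Y')^+\subseteq Y$, that is, $Y'\subseteq Y^\circ$. The same
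holds with the roles exchanged. In the remaining case $Y$ avoids
$\partial Y'$, and $Y\not\subseteq Y'$ because $\partial Y$ lies outside
$(Y')^+$. As $Y$ is connected, the two polymers are distant.

So a polymer incompatible with $Y$ contains a cell within distance two
of $\partial Y$. The sum of $|\zeta(Y')|e^{\ell(Y')}$ over such polymers
is at most $\Delta^2\ell(Y)\delta\le\ell(Y)$. This is the Koteck\'y--Preiss
condition~\cite{KP}. By \cite[Theorem~5.4]{FV}, $\log Z_\zeta(D)$ is then
the sum of terms $u(\Gamma)$ over the clusters $\Gamma$ of polymers in $D$,
and
\[
\sum_{\Gamma\ni Y}|u(\Gamma)|\le|\zeta(Y)|e^{\ell(Y)}.
\]
The last claim of the lemma follows, since passing to $\zeta'$ deletes the
clusters that contain a removed polymer.

Let $\overline\Gamma$ be the union of the polymers of $\Gamma$, which is
connected. We have $\sum_{\overline\Gamma\ni c}|u(\Gamma)|\le\delta_\zeta$ for
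each cell $c$. Put
$f_\zeta=\operatorname{Re}\sum_{\overline\Gamma\ni0}u(\Gamma)/|\overline\Gamma|$.
A cluster contributes equally to $\log|Z_\zeta(D)|$ and to $f_\zeta|D|$
unless $\overline\Gamma$ meets both $D$ and $D^c$. In that case
$\overline\Gamma$ meets $\partial D$, and the two contributions differ by at
most $|u(\Gamma)|$.
\end{proof}

\subsection{Stable ground states}\label{secStable}

For $g\in\Xi$ define the truncated activity
$\zeta^g(Y)=\varphi^g(Y)/Z^g(Y^\circ)$ if the denominator is non-zero and the
ratio has modulus at most $e^{-\kappa\ell(Y)}$. Otherwise put
$\zeta^g(Y)=0$. Let
\[
f=\max_{g\in\Xi}f_{\zeta^g},\qquad a_g=f-f_{\zeta^g}\ge0 .
\]

\begin{defn}
A ground state $g$ is \emph{stable} if $a_g=0$.
\end{defn}

Call a polymer $Y$ \emph{$g$-small} if $a_g\wid(Y)\le1$, and
\emph{$g$-large} otherwise. A polymer contained in a $g$-small polymer is
$g$-small.

\begin{lemma}\label{lemZ}
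For every $g\in\Xi$, every polymer $Y$ and every finite set $D$:
\begin{enumerate}[(a)]
\item $|\varphi^g(Y)|\le e^{f|Y|-2\kappa\ell(Y)}$.
\item If $Y$ is $g$-small, then $\varphi^g(Y)=\zeta^g(Y)Z^g(Y^\circ)$.
\item $|Z^g(D)|\le e^{f|D|+|\partial D|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove the three claims, in this order and for all $g$ together, by
induction on the number of cells of $Y$ or $D$. Note that
$|f|\le\delta\le1$.

(a) Take a configuration contributing to $\varphi^g(Y)$. The cells of
$\din Y$ are bad by Lemma~\ref{lemLocal}(a), and they form a connected
set. Let $\gamma\subseteq Y$ be the component of the bad cells containing
them. Then $|\gamma|\ge\ell(Y)/\Delta$.

The components $Y_j$ of $Y\setminus\gamma$ are polymers with
$\partial Y_j\subseteq\gamma$. The cells of $\din Y_j$ are good, and they
have a common label $h_j$ because they form a connected set. The sets
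$Y_j^\circ$ are full. Apply Lemma~\ref{lemLocal}(c) to each of them. By
Lemma~\ref{lemRep} the inner configurations sum to
$\prod_jZ^{h_j}(Y_j^\circ)$, and the outer configuration has bad set
exactly $\gamma$.

Since $\sum_j|\din Y_j|\le\Delta|\gamma|$, claim (c) for the smaller sets
$Y_j^\circ$ gives
\[
\prod_j|Z^{h_j}(Y_j^\circ)|\le e^{f|Y|+(1+2\Delta)|\gamma|}.
\]
There are at most $(e\Delta)^k$ choices of $\gamma$ with $k$ cells. By
Lemma~\ref{lemLocal}(b) and~\eqref{eqEta},
\[
|\varphi^g(Y)|\le e^{f|Y|}\sum_{k\ge\ell(Y)/\Delta}2^{-k}e^{-2\kappa\Delta k}
\le e^{f|Y|-2\kappa\ell(Y)} .
\]

(b) All polymers in $Y^\circ$ are $g$-small. By induction and
\eqref{eqNested}, $Z^g(Y^\circ)=Z_{\zeta^g}(Y^\circ)\ne0$. By (a) and
Lemma~\ref{lemCluster},
\[
\Bigl|\frac{\varphi^g(Y)}{Z^g(Y^\circ)}\Bigr|
\le\exp\bigl[-2\kappa\ell(Y)+a_g|Y|+2\delta\Delta\ell(Y)\bigr]
\le e^{-\kappa\ell(Y)},
\]
because $a_g|Y|\le a_g\wid(Y)\ell(Y)\le\ell(Y)$. So the activity of $Y$ is
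not truncated.

(c) Write $a=a_g$. If $a=0$, then $Z^g(D)=Z_{\zeta^g}(D)$ by (b), and
Lemma~\ref{lemCluster} applies. Suppose $a>0$. Let
$\xi(Y)=e^{-\kappa\ell(Y)}$ if $Y$ is $g$-large, and $\xi(Y)=0$ otherwise. A
$g$-large polymer has $\ell(Y)>1/a$, so
\[
|f_\xi|\le\delta_\xi\le\delta e^{-1/a}\le a/2 .
\]

In the sum defining $Z^g(D)$, fix the $g$-large polymers $Y_i$, and put
$E=D\setminus\bigcup_iY_i^+$. By (b) and~\eqref{eqNested}, the $g$-small
polymers sum to $Z_{\zeta'}(E)$, where $\zeta'$ is $\zeta^g$ restricted to
$g$-small polymers. By Lemma~\ref{lemCluster},
\[
|Z_{\zeta'}(E)|\le e^{(f-a/2)|E|+\delta|\partial E|}.
\]
Also $|\partial E|\le|\partial D|+\sum_i\ell(Y_i)$. Together with (a) this
gives
\begin{equation}\label{eqLarge}
|Z^g(D)|\le e^{f|D|+\delta|\partial D|}\sum_{\{Y_i\}}e^{-a|E|/2}
\prod_ie^{-(2\kappa-2\delta)\ell(Y_i)} .
\end{equation}

At most $(\Delta+1)\sum_i\ell(Y_i)$ cells of $D$ lie neither in $E$ nor in
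some $Y_i^\circ$. Applying Lemma~\ref{lemCluster} to $\xi$, we find
\[
e^{-a|E|/2}\le e^{-f_\xi|E|}\le e^{-f_\xi|D|}
\prod_iZ_\xi(Y_i^\circ)\,e^{\delta(2\Delta+1)\ell(Y_i)} .
\]
Since $\delta(2\Delta+3)\le\kappa$, the identity~\eqref{eqNested} bounds the
sum in~\eqref{eqLarge} by
$e^{-f_\xi|D|}Z_\xi(D)\le e^{\delta|\partial D|}$. This proves (c).
\end{proof}

\subsection{From numbers to vectors}\label{secDouble}

\begin{theorem}\label{thmWeights}
If $g$ is stable, then the weights $\phi^g$ satisfy
Assumption~\ref{asWeights}.
\end{theorem}

\begin{proof}
Every polymer is $g$-small, so $Z^g=Z_{\zeta^g}$ by Lemma~\ref{lemZ}(b).
Lemmas~\ref{lemCluster} and~\ref{lemZ}(a) then give, for every polymer
$Y\subset\Cy$,
\begin{equation}\label{eqScalar}
Z^g(Y)\ne0,\qquad|\varphi^g(Y)|\le e^{-\kappa\ell(Y)}|Z^g(Y)| .
\end{equation}

Let $X\subset\Sl$ be a polymer. Let $\hat X\subset\Cy$ be the union of $X$
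and its image under the reflection $t\mapsto2M+1-t$. The set $\hat X$ is
full, and its two boundaries are the doubles of those of $X$. Its one or
two components $Y$ are polymers, and $\sum_Y\ell(Y)\ge2\ell(X)$.

Two configurations $\omega,\omega'$ on $\Sl$ with the same $\sigma_0$ and
$\sigma_M$ form a configuration on $\Cy$ after $\omega'$ is reflected. This
preserves the status of every cell. Each $T_A$ is Hermitian, so the new
configuration has weight $w(\omega)\overline{w(\omega')}$. By
Lemmas~\ref{lemLocal}(c) and~\ref{lemRep},
\[
\|\Psi^g(X)\|^2=\prod_YZ^g(Y),\qquad\|\phi^g(X)\|^2=\prod_Y\varphi^g(Y).
\]
The theorem now follows from~\eqref{eqScalar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmParent}]
The set $D=U\times\{1,\dots,M\}$ is full. By \eqref{eqTFD} and
Lemma~\ref{lemRep}, $\Psi^g(D)=\ket{e^{-\beta H^g_U/2}}$. Take $F_c=F_{D,c}$,
and apply Theorem~\ref{thmWeights}, Lemma~\ref{lemFreeze} and
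Theorem~\ref{thmAbstract}.
\end{proof}

\begin{remark}\label{remOrder}
The thermofield double $\psi$ satisfies $q_c\psi=q_c(1-F_c)\psi$, and
$\|1-F_c\|\le1/6$. So every spin equals $g$ with probability at least
$35/36$, uniformly in $U$. When several ground states are stable, the
states we prepare therefore belong to distinct coexisting phases.
\end{remark}

\section{State preparation}\label{secAlg}

Throughout this section $g$ is stable, and we drop it from the notation.

\subsection{Quantum subroutines}

An \emph{$(\alpha,\eps)$-encoding} of a linear map $O$ is a circuit which,
when its ancillas start in $\ket0$ and are projected onto $\ket0$ at the
end, acts as a map $O'$ with $\|O-\alpha O'\|\le\eps$. A vector is regarded
as a map from $\C$. We use the following standard facts; for the first
three see~\cite{GSLW}.

\begin{enumerate}[(Q1)]
\item Encodings can be inverted to give adjoints. They can be composed,
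  and the factors $\alpha$ multiply. A sum $\sum_jt_jO_j$ is encoded with
  factor $\sum_j|t_j|\alpha_j$. An average $\E[O]$ of maps with a common
  factor $\alpha$, whose circuits are generated by an efficient classical
  sampler, is encoded with factor $\alpha$ by running the sampler on a
  uniform superposition of seeds.
\item From an $(\alpha,0)$-encoding of a Hermitian $G$, one can implement
  $e^{itG}$ to error $\eps$ with a number of calls polynomial in $\alpha$,
  $|t|$ and $1/\eps$.
\item From an $(\alpha,0)$-encoding of a vector $v$ with $\|v\|\ge\nu$, one
  obtains a $(1,\eps)$-encoding of $v/\|v\|$ with
  $O((\alpha/\nu)\log(1/\eps))$ calls.
\item Suppose $(1-s)G_0+sG_1$ has a unique ground state and gap at least
  $1/4$ for all $s\in[0,1]$. Then evolution along this path for time
  $O((1+\|G_1-G_0\|)^2/\eps)$ takes the ground state of $G_0$ to that of
  $G_1$, up to a phase and an error $\eps$~\cite{JRS}.
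\end{enumerate}

\subsection{Products in imaginary time}

A \emph{local term} is an explicitly given Hermitian operator of norm
$O(1)$ on at most $3^d$ qudits. The next lemma modifies the
imaginary-time evolution inside a thermofield double, at a cost
exponential only in the number of modified terms. It serves the same
purpose as quantum belief propagation~\cite{Hastings}. The proof uses the
harmonic measure of a strip, as in proofs of trace inequalities by
complex interpolation~\cite{SBT}.

\begin{lemma}\label{lemImag}
Let $G,G_1,\dots,G_p$ be sums of $O(m)$ local terms on $m$ qudits, such
that each $G_t-G$ is a sum of at most $E$ local terms, where $E\ge1$. Let
$P_1,\dots,P_p$ be tensor products of single-qudit projectors. There is a
linear map $\mathcal M$ with
\[
\mathcal M\ket{e^{-\beta G/2}}
=\ket{P_1e^{-\beta G_1/(2p)}\cdots P_pe^{-\beta G_p/(2p)}}
\]
that has, for every $\eps>0$, an $(e^{O(\beta E)},\eps)$-encoding of size
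polynomial in $m$, $p$, $e^{\beta E}$ and $1/\eps$.
\end{lemma}

\begin{proof}
Choose $\rho=O(E)$ so that each $O_t=(G-G_t)/\rho$ has a $(1,0)$-encoding.
The Dyson series can be written as
\[
e^{-sG_t}=e^{\rho s}\,\E\bigl[e^{-s_0G}O_te^{-s_1G}\cdots O_te^{-s_jG}\bigr],
\]
where $s_0,\dots,s_j$ are the gaps of a Poisson process of rate $\rho$ on
$[0,s]$. So the product in the lemma equals $e^{\beta\rho/2}$ times the
mean of a random product
\begin{equation}\label{eqWord}
Q_0e^{-s_1G}Q_1\cdots e^{-s_kG}Q_k,\qquad s_1+\dots+s_k=\beta/2,
\end{equation}
in which the $Q_i$ are contractions with explicit encodings.

We merge the exponentials one at a time. Let $T=s_1+s_2$. The function
$z\mapsto e^{-zG}Q_1e^{-(T-z)G}$ is analytic and bounded on the strip
$0\le\operatorname{Re}z\le T$. Its value at $s_1$ is therefore its mean
under the harmonic measure seen from $s_1$. Write
$Q_1(y)=e^{-iyG}Q_1e^{iyG}$. The boundary values are
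\[
Q_1(y)e^{-TG}\ \text{ at }z=iy,\qquad
e^{-TG}Q_1(y)\ \text{ at }z=T+iy .
\]
Absorb $Q_1(y)$ into $Q_0$ or $Q_2$ accordingly. After $k-1$ such steps,
\eqref{eqWord} is written as $\E[Le^{-\beta G/2}R]$. Here $L$ and $R$ are
products of the $Q_i$ and of $2(k-1)$ real-time evolutions in total. Since
$\ket{LOR}=(L\otimes R^{\mathsf T})\ket O$, we can take
\[
\mathcal M=e^{\beta\rho/2}\,\E[L\otimes R^{\mathsf T}].
\]

It remains to encode this average. The number of Poisson points has mean
$\beta\rho/2$. The map $z\mapsto e^{i\pi z/T}$ sends the harmonic measure to
a Cauchy distribution. So the side of the strip and the time $y$ can be
sampled efficiently, and $|y|$ has an exponential tail on the scale
$T\le\beta$. The operators $L\otimes R^{\mathsf T}$ are contractions and are
Lipschitz in the times. We may therefore truncate $k$ and the times at
polynomial values and sample to finite precision, changing the mean by
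at most $\frac12\eps e^{-\beta\rho/2}$. Transposes of local terms are local
terms, so (Q1) and (Q2) complete the proof.
\end{proof}

For finite $W\subset\Z^d$ let $G_W=\sum_{x:B(x)\subseteq W}(\Phi_x+V_x)$,
acting on all the qudits of $W$. We prepare its thermofield double by
merging regions recursively, a strategy due to Bilgin and
Boixo~\cite{BB}. In the next two lemmas $b\ge2$ is an integer and $C_1$
is an arbitrary constant. The bounds on circuit sizes and running times
may depend on $C_1$.

\begin{lemma}\label{lemMerge}
If $|W|^{1-1/d}\le b$, then the thermofield double of $G_W$ has a
$(1,e^{-C_1\beta b})$-encoding that can be constructed in time
$e^{O(\beta b)}$.
\end{lemma}

\begin{proof}
Let $m=|W|\ge2$. For each coordinate $i$, let $I_i$ be the interval of
integers $j$ such that both $\{x_i\le j\}$ and $\{x_i\ge j\}$ contain at
least $m/(4d)$ points of $W$. The box $\prod_iI_i$ contains at least $m/2$
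points of $W$, so some $I_i$ has at least $(m/2)^{1/d}$ elements. For one
of them, the hyperplane $\{x_i=j\}$ contains at most $2m^{1-1/d}$ points
of $W$. Split $W$ along this hyperplane into $W_1$ and $W_2$, sharing out
the points on it so that both parts have at least $m/(4d)$ points.

Then $G_W-G_{W_1}-G_{W_2}$ consists of at most $E=O(m^{1-1/d})$ local
terms. In particular, the partition functions of $G_W$ and of
$G_{W_1}+G_{W_2}$ agree up to a factor $e^{O(\beta E)}$. Apply
Lemma~\ref{lemImag} with $p=1$, and then (Q3), both with accuracy $\eps'$.
This prepares the state for $W$ with $e^{O(\beta E)}\log(1/\eps')$ calls to
the circuits for $W_1$ and $W_2$. The new error is at most
$e^{O(\beta E)}$ times the sum of $\eps'$ and the errors of those circuits.

The recursion ends at single sites and has depth $O(\log b)$. Along any
branch the sizes $m$ decrease geometrically, so the values of $E$ sum to
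$O(b)$. The final error is thus $e^{O(\beta b)}\eps'$, and we may take
$\log(1/\eps')=O(\beta b)$. The total size is
$e^{O(\beta b)}(\beta b)^{O(\log b)}=e^{O(\beta b)}$.
\end{proof}

\subsection{The operator of a polymer}

\begin{lemma}\label{lemAX}
There is a constant $C_2=C_2(d,r,J)$ such that the following holds for
every polymer $X\subset\Sl$ with $\ell(X)\le b$. In time $e^{O(\beta b)}$, and
with probability at least $1-e^{-C_1\beta b}$, a quantum algorithm outputs
a description of an $(e^{C_2\beta\ell(X)},e^{-C_1\beta b})$-encoding of
$A_X$.
\end{lemma}

\begin{proof}
Put $\ell=\ell(X)$, $W=\pi(X)$ and $z^2=\Tr e^{-\beta G_W}$. Define
$u=\phi(X)/z$ and $v=\Psi(X)/z$, so that $A_X=\ket u\bra v/\|v\|^2$.

Call a site $x\in W$ \emph{deep} if it is at distance more than $3$ from
$\pi(\partial X)$. All but at most $7^d\ell$ sites of $W$ are deep. For
deep $x$, the connected set $B_3(\{x\})\times\{1,\dots,M\}$ meets $X$ and
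avoids $\partial X$, so it lies in $X$. Hence
$B_2(\{x\})\times\{1,\dots,M\}\subseteq X^\circ$.

Now let $X^\circ\subseteq D\subseteq X$. For deep $x$, the terms $\Phi_x$ and
$V_x$ appear identically in $G_W$ and in every $H_{D_t}$. So $H_{D_t}-G_W$
is a sum of $O(\ell)$ local terms on $W$. By Lemma~\ref{lemGeom}(d),
Lemma~\ref{lemMerge} applies to $W$. Combining it with \eqref{eqProduct} and
Lemma~\ref{lemImag}, we encode $\Omega(D)/z$ with factor $e^{O(\beta\ell)}$.
The qudits over $W$ that do not belong to cells of $X$ end in the state
$\ket g$, and we treat them as ancillas.

Taking $D=X$ encodes $v$. The sum~\eqref{eqPhi} has at most $2^{\Delta\ell}$
terms, so $u$ is also encoded with factor $e^{O(\beta\ell)}$. In both cases
any prescribed accuracy $e^{-O(\beta b)}$ costs time $e^{O(\beta b)}$.

Next we bound $\|v\|$ from below. Let $W_0$ be the set of sites whose
whole column lies in $X$, and put $X_0=W_0\times\{1,\dots,M\}$. The
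complement of $X_0$ is the union of the columns that meet $X^c$, so $X_0$
is full. Each column over $W\setminus W_0$ contains a cell of
$\partial X$, so $|X\setminus X_0|\le M\ell$. Freezing these cells by
Lemma~\ref{lemFreeze}, and using \eqref{eqTFD}, gives
\[
\Tr e^{-\beta H_{W_0}}=\|\Psi(X_0)\|^2\le4^{M\ell}\|\Psi(X)\|^2 .
\]
Every deep site $x$ has $B_3(\{x\})\subseteq W_0$. So $G_W$ and $H_{W_0}$
differ by $O(\ell)$ local terms and $O(\ell)$ qudits, and
$z^2\le e^{O(\beta\ell)}\Tr e^{-\beta H_{W_0}}$. As $M\le\beta$, we conclude
that $\|v\|\ge e^{-O(\beta\ell)}$.

Finally, run the encoding of $v$ independently $e^{O(\beta b)}$ times and
measure its ancillas. By Hoeffding's inequality this estimates
$\|v\|^2$ to any prescribed relative accuracy $e^{-O(\beta b)}$, with the
required probability. Compose the encodings of $\bra v$ and $\ket u$, and
divide the factor by the estimate.
\end{proof}

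\subsection{The algorithm}

\begin{algorithm}\label{algMain}
Given $U$ and $\eps$, let $D=U\times\{1,\dots,M\}$ and
$b=\lceil\log(C_3n/\eps)\rceil$, where $C_3$ is a large absolute constant.
\begin{enumerate}
\item For each qudit $c$ of $D$, list the terms of $F_{D,c}$ of degree at
  most $b$.
\item Encode $A_X$ for each polymer $X\subseteq D$ with $\ell(X)\le b$.
\item Combine these circuits into an encoding of each truncated series.
  Let $\tilde F_c$ be the operator that this circuit encodes exactly.
  Encode $\tilde K=\sum_c\tilde F_c^\dagger q_c\tilde F_c$.
\item Start with every qudit in the state $\ket g$, and simulate adiabatic
  evolution along $(1-s)N+s\tilde K$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
By Lemma~\ref{lemFreeze}(a), step (1) takes time $e^{O(b)}(Mn)^{O(1)}$.
Step (2) involves at most $Mne^{O(b)}$ polymers. Choose $C_1$ large. By
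Lemma~\ref{lemAX}, the step takes time $e^{O(\beta b)}$ and succeeds for all
of them with probability at least $1-\eps/4$. Assume that it does.

The surfaces of the polymers in a listed word sum to at most $b$. So the
word is encoded with factor at most $e^{C_2\beta b}$, and with error at
most $b2^be^{-C_1\beta b}$. There are at most $2e^{\kappa b/2}$ words for each
$c$. By Lemma~\ref{lemFreeze}(b), the terms of degree greater than $b$ have
total norm at most $e^{-b}$. For $C_1$ large we thus have
$\|\tilde F_c-F_{D,c}\|\le2e^{-b}$, and so
\[
\|\tilde K-K\|\le20ne^{-b}\le20\eps/C_3 .
\]
Moreover $\tilde K$ is Hermitian, and it has an
$(e^{O(\beta b)},0)$-encoding of size $e^{O(\beta b)}$.

Since $K\ge0$, Theorem~\ref{thmParent} shows that the thermofield double is
the unique ground state of $K$, with gap at least $1/2$. For $C_3$ large,
the ground state of $\tilde K$ is therefore within $\eps/4$ of it. Likewise
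$(1-s)N+s\tilde K$ has a unique ground state and gap at least $1/4$ for
every $s$. As $\|\tilde K-N\|=O(n)$, (Q4) shows that evolution for time
$O(n^2/\eps)$ reaches the ground state of $\tilde K$ to within $\eps/4$.

We simulate this evolution to within $\eps/4$ by cutting it into
$(n/\eps)^{O(1)}$ intervals, holding $s$ constant on each, and applying
(Q2). The total error is at most $\eps$, and the total time is
$e^{O(\beta b)}=(n/\eps)^{O(\beta)}$.
\end{proof}

\section{Conclusions}\label{secConclude}

We end with three questions that our results leave open.

\subsection{Dependence on the temperature}
Theorem~\ref{thmParent} is uniform in $\beta$. The exponent $C\beta$ enters
through Lemma~\ref{lemAX}, which pays for a whole column whenever the
boundary of a polymer meets it.

\begin{openprob}
Can the states of Theorem~\ref{thmMain} be prepared in time polynomial in
$n$, $\beta$ and $1/\eps$? Can the dependence on $n$ be made nearly linear?
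\end{openprob}

\subsection{Other boundary conditions}
We have treated pure phases, selected by stable boundary conditions. On
a torus one would also have to discard contours that wind around it and
combine the stable phases with the correct weights. We have not done
this. Unstable or mixed boundary conditions force macroscopic
interfaces and appear to need a different approach.

\begin{openprob}
Give a polynomial-time algorithm for periodic and for unstable boundary
conditions.
\end{openprob}

\subsection{Beyond weak perturbations}
Our proof of the gap is perturbative, because it requires the operators
$F_c$ to be close to the identity.

\begin{openprob}
Does every pure thermal phase with exponential decay of correlations
have a purification that is the unique gapped ground state of a
quasi-local Hamiltonian?
\end{openprob}

\begin{thebibliography}{99}

\bibitem{BB} E.~Bilgin and S.~Boixo, \emph{Preparing thermal states of
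quantum systems by dimension reduction}, arXiv:1008.4162.

\bibitem{BI} C.~Borgs and J.~Z. Imbrie, \emph{A unified approach to phase
diagrams in field theory and statistical mechanics}, Comm. Math. Phys.
\textbf{123} (1989), 305--328.

\bibitem{BKU} C.~Borgs, R.~Koteck\'y and D.~Ueltschi, \emph{Low temperature
phase diagrams for quantum perturbations of classical spin systems},
Comm. Math. Phys. \textbf{181} (1996), 409--446.

\bibitem{BK} F.~G.~S.~L. Brand\~ao and M.~J. Kastoryano, \emph{Finite
correlation length implies efficient preparation of quantum thermal
states}, arXiv:1609.07877.

\bibitem{BHM} S.~Bravyi, M.~B. Hastings and S.~Michalakis,
\emph{Topological quantum order: stability under local perturbations},
J. Math. Phys. \textbf{51} (2010), 093512; arXiv:1001.0344.

\bibitem{CKG} C.-F. Chen, M.~J. Kastoryano and A.~Gily\'en, \emph{An
efficient and exact noncommutative quantum Gibbs sampler},
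arXiv:2311.09207.

\bibitem{CR} C.-F. Chen and C.~Rouz\'e, \emph{Quantum Gibbs states are
locally Markovian}, arXiv:2504.02208.

\bibitem{DFF} N.~Datta, R.~Fern\'andez and J.~Fr\"ohlich,
\emph{Low-temperature phase diagrams of quantum lattice systems. I},
J. Stat. Phys. \textbf{84} (1996), 455--534.

\bibitem{FFG} R.~Fern\'andez, P.~A. Ferrari and N.~L. Garcia, \emph{Loss
network representation of Peierls contours}, Ann. Probab. \textbf{29}
(2001), 902--937.

\bibitem{FV} S.~Friedli and Y.~Velenik, \emph{Statistical Mechanics of
Lattice Systems}, Cambridge University Press, 2017.

\bibitem{GKZ} D.~Gamarnik, B.~T. Kiani and A.~Zlokapa, \emph{Slow mixing of
quantum Gibbs samplers}, arXiv:2411.04300.

\bibitem{GMC} Y.~Ge, A.~Moln\'ar and J.~I. Cirac, \emph{Rapid adiabatic
preparation of injective PEPS and Gibbs states}, arXiv:1508.00570.

\bibitem{GSLW} A.~Gily\'en, Y.~Su, G.~H. Low and N.~Wiebe, \emph{Quantum
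singular value transformation and beyond}, STOC 2019; arXiv:1806.01838.

\bibitem{GK} C.~Gruber and H.~Kunz, \emph{General properties of polymer
systems}, Comm. Math. Phys. \textbf{22} (1971), 133--161.

\bibitem{Hastings} M.~B. Hastings, \emph{Quantum belief propagation: an
algorithm for thermal quantum systems}, Phys. Rev. B \textbf{76} (2007),
201102.

\bibitem{HM} T.~Helmuth and R.~L. Mann, \emph{Efficient algorithms for
approximating quantum partition functions at low temperature},
arXiv:2201.06533.

\bibitem{HPR} T.~Helmuth, W.~Perkins and G.~Regts, \emph{Algorithmic
Pirogov--Sinai theory}, Probab. Theory Related Fields \textbf{176} (2020),
851--895.

\bibitem{JRS} S.~Jansen, M.-B. Ruskai and R.~Seiler, \emph{Bounds for the
adiabatic approximation with applications to quantum computation},
J. Math. Phys. \textbf{48} (2007), 102111.

\bibitem{Kim} L.~Kim, \emph{Rapid mixing of quantum spin chains at any
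finite temperature}, arXiv:2610.01190.

\bibitem{KT} J.~R. Kirkwood and L.~E. Thomas, \emph{Expansions and phase
transitions for the ground state of quantum Ising lattice systems},
Comm. Math. Phys. \textbf{88} (1983), 569--580.

\bibitem{KP} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for
abstract polymer models}, Comm. Math. Phys. \textbf{103} (1986), 491--498.

\bibitem{MKS} R.~Ma, V.~Khemani and S.~Sang, PRX Quantum \textbf{7} (2026),
033052.

\bibitem{RF} C.~Rouz\'e and D.~Stilck Fran\c ca, \emph{Rapid mixing of Gibbs
samplers via quantum Dobrushin--Shlosman conditions}, arXiv:2610.03578.

\bibitem{RFA} C.~Rouz\'e, D.~Stilck Fran\c ca and \'A.~M. Alhambra,
\emph{Efficient thermalization and universal quantum computing with
quantum Gibbs samplers}, arXiv:2403.12691.

\bibitem{SMBB} \v S.~\v Sm\'id, R.~Meister, M.~Berta and R.~Bondesan,
\emph{Polynomial time quantum Gibbs sampling for Fermi--Hubbard model at
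any temperature}, arXiv:2501.01412.

\bibitem{SBT} D.~Sutter, M.~Berta and M.~Tomamichel, \emph{Multivariate
trace inequalities}, Comm. Math. Phys. \textbf{352} (2017), 37--58.

\bibitem{Timar} \'A.~Tim\'ar, \emph{Boundary-connectivity via graph theory},
Proc. Amer. Math. Soc. \textbf{141} (2013), 475--480.

\bibitem{TZ} Y.~Tong and Y.~Zhan, \emph{Fast mixing of weakly interacting
fermionic systems at any temperature}, arXiv:2501.00443.

\bibitem{Vuong} T.-D. Vuong, \emph{A computational phase diagram for the
transverse field Ising model}, arXiv:2610.02079.

\bibitem{YK} C.~Yin and V.~Khemani, \emph{Fast mixing and thermal phases
from strong decay of correlations}, arXiv:2611.17433.

\bibitem{Z} M.~Zahradn\'ik, \emph{An alternate version of Pirogov--Sinai
theory}, Comm. Math. Phys. \textbf{93} (1984), 559--581.

\bibitem{TFIM} \emph{Mixing of quantum Gibbs samplers across the phase
transition of the transverse-field Ising model}, arXiv:2612.38475.

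\bibitem{Slow} \emph{Slowdowns from phase coexistence for quasi-local
quantum Gibbs samplers}, arXiv:2612.39095.

\end{thebibliography}

\end{document}
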